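# Convergence of Debye layers at a moving liquid interface: a rigorous derivation of the Taylor–Melcher leaky dielectric model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The leaky dielectric model of Taylor and Melcher is the standard description of two poorly conducting liquids in an electric field. It replaces the ions by Ohm's law in the bulk and by a convected charge on the interface. Its existing derivations from ionic transport are formal. We prove that it is the zero Debye length limit of the two-phase Poisson–Nernst–Planck–Stokes free boundary problem in a three-dimensional periodic box. Convergence holds on every compact time interval on which the limit solution is smooth, at the optimal $L^2$ rate $\delta^{1/2}$ in the Debye length $\delta$. No smallness is imposed on the field, the surface charge, the deformation or the contrast between the liquids. The result allows any number of reacting species, and it includes fields so strong that the Debye layer is fully nonlinear. The two main difficulties are the concentration of charge on an unknown moving surface and the large amplitude of the layer. We handle the first by estimating a primitive of the charge in Lagrangian coordinates, and the second by an entropy inequality on the lines normal to the interface.

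## 1. Introduction

An electric field applied to two immiscible, weakly conducting liquids drives charge to their interface. It then pulls on this charge and sets the liquids in motion. Taylor [16] used this mechanism to explain why some drops flatten in a field. The resulting leaky dielectric model [11, 14] underlies much of the theory of electrified drops and jets.

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ be divided into phases $\Omega_\pm(t)$ by a closed surface $\Gamma(t)$. Let $n$ be the unit normal pointing into $\Omega_+(t)$, and put $\kappa=\operatorname{div}_\Gamma n$ and $[\![f]\!]=f_+-f_-$. The electric field is $E=-\nabla\phi$, where $\phi+E_*\cdot x$ is periodic and continuous, and $E_*\in\mathbb R^3$ is the applied field. The flow obeys
$$
\begin{cases}
\operatorname{div}\mathbb S=0,\quad \operatorname{div}u=0&\text{in }\Omega_\pm(t),\\
[\![u]\!]=0,\quad [\![\mathbb S]\!]n=\gamma\kappa n,\quad V_n=u\cdot n&\text{on }\Gamma(t),
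\end{cases}\tag{1.1}
$$
where $\mathbb S=\mu(\nabla u+\nabla u^T)-p\mathbb I+\epsilon E\otimes E$ and $V_n$ is the normal velocity. The viscosity $\mu$ and permittivity $\epsilon$ are positive constants in each phase, and $\gamma>0$ is the surface tension. The isotropic part of the Maxwell stress is included in $p$. The leaky dielectric model closes (1.1) by
$$
\begin{cases}
\operatorname{div}E=0&\text{in }\Omega_\pm(t),\\
q=[\![\epsilon E\cdot n]\!],\quad \dfrac{Dq}{Dt}+q\operatorname{div}_\Gamma u+[\![\sigma E\cdot n]\!]=0&\text{on }\Gamma(t).
\end{cases}\tag{1.2}
$$
Here $q$ is the surface charge, $\sigma$ is the piecewise constant conductivity, and $D/Dt$ is the material derivative.

The current is really carried by ions. For species with concentrations $c_i$, valences $z_i$ and piecewise constant diffusivities $D_i>0$, $1\le i\le d$, the electrokinetic closure of (1.1) is
$$
\begin{cases}
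\partial_tc_i+u\cdot\nabla c_i=\operatorname{div}\big(D_i(\delta^2\nabla c_i-\lambda\delta z_ic_iE)\big)+R_i(c)&\text{in }\Omega_\pm(t),\\
\lambda\delta\operatorname{div}(\epsilon E)=z\cdot c&\text{in }\Omega_\pm(t),\\
c_{i,+}=l_ic_{i,-},\quad[\![D_i(\delta\nabla c_i-\lambda z_ic_iE)\cdot n]\!]=[\![\epsilon E\cdot n]\!]=0&\text{on }\Gamma(t).
\end{cases}\tag{1.3}
$$
The $R_i$ are reaction rates and the $l_i>0$ are partition coefficients. This is Saville's model [14] with the interface conditions of [12, 19]. The unit of time is the charge relaxation time, $\delta$ is the relative Debye length, and $\lambda$ is the applied voltage across one Debye length in thermal units. Thus $\lambda=\delta$ corresponds to a thermal voltage across the whole box. For given liquids, the electric Reynolds number is proportional to $\lambda^2$. Fixing $\lambda$ therefore keeps charge convection of order one as the size of the system grows.

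The interface carries no charge in (1.3), so the charge $q$ in (1.2) must emerge from a layer of thickness $\delta$. Baygents and Saville [2] and Schnitzer and Yariv [15] studied this limit by matched asymptotics for $\delta\ll\lambda\ll1$, and Zholkovskij, Masliyah and Czarnecki [19] treated weak fields. These works concern steady, nearly spherical drops without charge convection. The closest work to ours is that of Mori and Young [12], who formally obtained the dynamic model (1.2) in general geometry from a weak electrolyte limit, for $\lambda\ll1$. Rigorous results on small Debye length, such as [5, 8, 17, 18], concern a single medium in a fixed domain and do not produce a convected surface charge. To our knowledge, no convergence theorem linking (1.3) to (1.2) is available in any scaling.

We prove such a theorem, uniformly for bounded $\lambda$. There are two main difficulties.

1. The charge density has size $1/\delta$ near a surface that is itself unknown. In Lagrangian coordinates, a standard setting for capillary free boundaries [6], charge conservation says that the total current is divergence free. This equation involves only a primitive of the charge, the electric displacement, and contains no singular coefficient. Primitives of conserved densities have been used for one-dimensional layers in [3, 17].
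2. The layer has amplitude of order one, so nonlinear energy estimates alone give only a short existence time. We first show that tangential derivatives and normal fluxes converge uniformly. This step uses conormal spaces [7, 10] and the structure of elliptic equations in laminates [4]. On each normal line, what remains is a one-dimensional electrodiffusion problem driven by a known current. Its entropy bounds the layer without any smallness assumption.

Section 2 gives the Lagrangian formulation and the main results. Section 3 treats the linear problems, and Section 4 proves convergence. The appendices contain the local existence proof and some analytic tools.

## 2. Statement of main results

**Notation.**

- $\Gamma$ and $\Omega_\pm$ denote the initial interface and phases. The surface $\Gamma$ is smooth and embedded, and need not be connected. Its surface measure is $dS$.
- The signed distance $s$ to $\Gamma$ is positive in $\Omega_+$ and smooth on $\{|s|<3s_0\}$. We put $\nu=\nabla s$, $U=\{|s|<2s_0\}$, $U'=\{|s|<s_0\}$ and $y=s/\delta$. The indicator of $\{|s|\le\delta\}$ is $\mathbf 1_\delta$. A *normal line* is a segment $s\mapsto x'+s\nu(x')$ in $U$ with $x'\in\Gamma$. The vectors $\mathsf t_1,\mathsf t_2$ form any orthonormal pair with $\mathsf t_1\times\mathsf t_2=\nu$.
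- $Z$ is a finite family of smooth divergence-free vector fields tangent to $\Gamma$ that generates all smooth fields tangent to $\Gamma$ (see Appendix B). The space $H^j_{co}$ has norm $\|f\|_j^2=\sum_{|\alpha|\le j}\|Z^\alpha f\|_{L^2}^2$. We fix an integer $m\ge10$ and set
$$H^1_\pm=H^1(\Omega_+\cup\Omega_-),\qquad Y=H^m_{co}\cap H^1_\pm .$$
- $|f|_r$ is the norm of $H^r_\Gamma=H^r(\Gamma)$. For a flow map, $|X|_r$ means $|X-\mathrm{id}|_r$.
- On a time interval $\mathcal I$, we write $L^2Y$ for $L^2(\mathcal I;Y)$, and similarly for other spaces. We also put
$$\|f\|_{j,\mathcal I}=\|f\|_{L^2H^j_{co}},\qquad [f]=\operatorname*{ess\,sup}_x\|f(\cdot,x)\|_{L^2(\mathcal I)}\le\|f\|_{L^2L^\infty}.$$

### 2.1. Assumptions and reformulation

Let $z\ne0$. Fix a bulk state $\bar c\in(0,\infty)^d$ that is constant in each phase and satisfies $z\cdot\bar c=0$. Define $\sigma$ and $\theta\in\mathbb R^d$ by
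$$\sigma=\sum_iz_i^2D_i\bar c_i,\qquad \bar c_{i,+}=l_i\bar c_{i,-}e^{\lambda\theta_i}.\tag{2.1}$$
If the two bulk liquids are in electrochemical equilibrium, then $\lambda\theta=-z\psi_G$, where $\psi_G$ is the Galvani potential in thermal units.

In each phase we assume that $R\in C^\infty(\mathbb R^d;\mathbb R^d)$, $R(\bar c)=0$ and $z\cdot R=\theta\cdot R=0$. For $c\ge0$ we also assume
$$|\nabla R(c)|\le C(1+|c|),\qquad R_i(c)\ge0\ \text{ if }c_i=0,\qquad \sum_iR_i(c)\log\frac{c_i}{\bar c_i}\le0\ \text{ if }c>0.\tag{2.2}$$
Examples are strong electrolytes, where $R=0$, and the mass-action dissociation $S\rightleftharpoons C^++A^-$ of [12, 14] with the bulk liquids in equilibrium.

Let $k_i=\bar c_{i,-}$ in $\Omega_-$ and $k_i=l_i\bar c_{i,-}$ in $\Omega_+$, and write
$$c_i=k_i(1+\lambda w_i),\qquad\bar c_i=k_i(1+\lambda\bar w_i),\qquad\mathcal R(w)=\lambda^{-1}R(c).$$
The partition condition says that $w$ is continuous across the interface. For bounded $\lambda$ and $\theta$, the function $\mathcal R$ and its derivatives are uniformly bounded on bounded sets, and $\mathcal R(\bar w)=0$.

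We normalize $u$ and $p$ to have mean zero. Let $X$ be the flow of $u$. From now on, except in Theorem 2.2, all unknowns are composed with $X$, and $\varphi=\phi\circ X$. Put
$$
\begin{gathered}
F=\nabla X,\quad A=\operatorname{adj}F,\quad G=AA^T,\quad N=A^T\nu=F\mathsf t_1\times F\mathsf t_2,\quad E=-A^T\nabla\varphi,\\
\mathsf S_A(v,\pi)=\big(\mu(\nabla vA+(\nabla vA)^T)-\pi\mathbb I\big)A^T,\qquad P=\mathsf S_A(u,p)+\epsilon(E\otimes E)A^T,\\
\mathbf D=-\epsilon G\nabla\varphi,\qquad J_i=-D_iG(k_i\delta\nabla w_i+z_ic_i\nabla\varphi).
\end{gathered}
$$
Since $\det F=1$, we have $A=F^{-1}$. Changing variables in the weak formulations turns (1.1) and (1.3), including their interface conditions, into the following equations in distributions on $\mathbb T^3$:
$$X_t=u,\qquad\operatorname{tr}(\nabla uA)=0,\qquad\operatorname{div}P=\gamma\kappa N\,dS,\qquad X(0)=\mathrm{id},\tag{2.3}$$
$$k_i\partial_tw_i+\delta\operatorname{div}J_i=\mathcal R_i,\qquad\delta\operatorname{div}\mathbf D=\sum_iz_ik_i(w_i-\bar w_i),\qquad w(0)=w_0.\tag{2.4}$$
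Here $X-\mathrm{id}$ and $\varphi+E_*\cdot x$ are periodic with mean zero, and $\kappa=\kappa(X)$ is the curvature of $X(\Gamma)$. By (2.4), the total current is divergence free:
$$\operatorname{div}I=0,\qquad I=\mathbf D_t+\sum_iz_iJ_i.\tag{2.5}$$

Quantities belonging to the limit problem carry a bar. The limit problem consists of (2.3) and
$$\operatorname{div}\bar I=0,\quad \bar I=\bar{\mathbf D}_t+\sum_iz_i\bar J_i,\quad\bar J_i=-D_iz_i\bar c_i\bar G\nabla\bar\varphi,\quad\operatorname{div}\bar{\mathbf D}(0)=q_0\,dS,\tag{2.6}$$
where $q_0\in C^\infty(\Gamma)$ has mean zero. Since $\sum_i z_i\bar J_i=\sigma\bar{\mathbf D}/\epsilon$, we have $\operatorname{div}\bar{\mathbf D}=\operatorname{div}\bar J_i=0$ in each phase. On $\Gamma$, (2.6) reads $\partial_t(q|\bar N|)+|\bar N|[\![\sigma\bar E\cdot\bar n]\!]=0$. As $|\bar N|$ is the area ratio, this is exactly (1.2).

A solution is called *regular* if each $X(t)$ is a volume-preserving bi-Lipschitz map of $\mathbb T^3$ and
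$$F,\nabla\varphi\in H^1Y,\qquad p\in L^2Y,\qquad\kappa\in CH^{m-1}_\Gamma\cap L^2H_\Gamma^{m-1/2}.$$
For (2.4) we also require $w\in CY$, $\nabla w\in L^2Y$, $w_t\in L^2L^2$ and $c\ge0$. All gradients are taken on the whole torus. A solution of (1.1)–(1.2) that is smooth up to the interface from both sides is regular. Proposition 3.1 provides a regular solution of the limit problem, for some time, for every $\Gamma$, $q_0$ and $E_*$.

### 2.2. Main results

We assume that $c(0)\ge0$, that $\int z\cdot c(0)\,dx=0$, and that
$$\|(w_0,\delta\nabla w_0,E(0))\|_{L^\infty}+\delta^{-1/2}\|(w_0-\bar w,\,E(0)-\bar E(0))\|_m\le L.\tag{2.7}$$
This describes an initial layer of thickness $\delta$ and arbitrary amplitude, which need not be in equilibrium. Such data exist for every $q_0$ (Lemma B.2).

**Theorem 2.1.** *Let the limit problem (2.3), (2.6) have a regular solution on $[0,T]$, and let $L\ge1$. There are $\delta_0,C>0$ with the following property. If $0<\delta\le\delta_0$, $0<\lambda\le L$, $|\theta|\le L$ and (2.7) holds, then (2.3)–(2.4) has a unique regular solution on $[0,T]$. It satisfies $|F|+|\nabla\varphi|+|w|\le C$, and for $0\le j\le m$,*
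$$\sup_{[0,T]}\|(F-\bar F,\nabla\varphi-\nabla\bar\varphi,w-\bar w)\|_j+\|(\nabla u-\nabla\bar u,p-\bar p)\|_{j,(0,T)}\le C\delta^{\frac{m-j}{2m}}.\tag{2.8}$$

In the original variables this gives the following.

**Theorem 2.2.** *Under the same assumptions, (1.1), (1.3) has a strong solution on $[0,T]$. There are volume-preserving, uniformly bi-Lipschitz maps $\Psi(t)$ taking $\bar\Omega_\pm(t)$ onto $\Omega_\pm(t)$ such that $|\Psi-\mathrm{id}|\le C\delta^{\frac12-\frac1{2m}}$ and*
$$
\begin{aligned}
\sup_{[0,T]}\Big(&\|\Psi-\mathrm{id}\|_{H^1}+\|E\circ\Psi-\bar E\|_{L^2}+\Big\|\frac{z\cdot c}{\lambda\delta}\circ\Psi-q\,dS_{\bar\Gamma(t)}\Big\|_{H^{-1}}\Big)\\
&+\|u\circ\Psi-\bar u\|_{L^2(0,T;H^1)}\le C\delta^{1/2}.
\end{aligned}
$$
*At every time $t$ with $q(t)\not\equiv0$, we have $\liminf_{\delta\to0}\delta^{-1/2}\|(E\circ\Psi-\bar E)(t)\|_{L^2}>0$.*

**Remark 2.1.**

- For fixed $\lambda>0$, the Galvani potential is arbitrary and the concentrations may vary by order one in the layer. The choice $\lambda=\delta$, $\theta=0$ is the scaling of [12, Section 4.1], here with finite reaction rates.
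- When $\lambda\to0$, we require $\psi_G=O(\lambda)$. We do not treat a fixed Galvani potential with $\lambda\to0$, which is studied formally in [15] and [12, Section 5]. Nor do we treat instantaneous reactions.
- Mori and Young [12] find that a steady layer breaks down where surface compression exceeds charge relaxation. No condition excluding this is needed on a finite time interval. The limit model can have singular solutions (see [13]), and we make no claim beyond a singularity.

## 3. Regularity of the linearized problems

In local coordinates $\kappa(X)=-g^{ab}n\cdot\partial_a\partial_bX$, where $g$ is the induced metric. Hence
$$\partial_t\kappa(X)=\mathcal K(X)X_t,\qquad\mathcal K(X)=b_2\nabla_\Gamma^2+b_1\nabla_\Gamma .$$
The coefficients are smooth functions of $(x,\nabla_\Gamma X)$, and $b_1$ also depends affinely on $\nabla_\Gamma^2X$. The principal part of $\mathcal K(X)v$ is that of $-\Delta_g(n\cdot v)$.

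Let $\mathcal I=(t_0,t_0+\tau)$ with $\tau\le1$. Let $X$ be given, with $X-\mathrm{id}$ periodic of mean zero, $F\in H^1Y$ and $u=X_t$. Assume that $X(t_0)$ is volume preserving and bi-Lipschitz, and that
$$\|F(t_0)\|_{L^\infty}+|X(t_0)|_{m-1/2}\le K,\qquad\tau^{1/2}\big(\|\nabla u\|_{L^2L^\infty}+\|u\|_{L^2H_\Gamma^{m-1/2}}\big)\le\varsigma.\tag{3.1}$$
The number $\varsigma=\varsigma(K)$ will be small. The inverse of $X(t_0)$ has gradient $A(t_0)\circ X(t_0)^{-1}$, so every $X(t)$ is bi-Lipschitz with constants controlled by $K$. Constants $C_K$ are independent of $\tau$, $\delta$ and $\lambda$.

We consider the periodic problems
$$\operatorname{div}(\epsilon G\nabla\psi+f)=0,\tag{E}$$
$$k_i\psi_t=\delta\operatorname{div}(D_ik_iG\,\delta\nabla\psi+f)+g,\tag{P}$$
$$
\begin{cases}
\displaystyle\int(\mathsf S_A(v,\pi)+f):\nabla\psi\,dx+\langle\gamma\zeta N+f_\Gamma,\psi\rangle_\Gamma=0\quad\text{for all mean-zero }\psi\in H^1,\\
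\operatorname{tr}(\nabla vA)=g\ \text{ modulo constants},\qquad\zeta_t=\mathcal K(X)v+h\ \text{ on }\Gamma.
\end{cases}\tag{S}
$$
In (S), $v$ and $\pi$ have mean zero. We write $|\zeta|_{(j)}=\sup_{\mathcal I}|\zeta|_{j-1}+\|\zeta\|_{L^2H_\Gamma^{j-1/2}}$.

**Lemma 3.1.** *For small $\varsigma(K)$, these problems have unique energy solutions (up to constants in (E)). They satisfy, respectively,*
$$\|\nabla\psi\|_0\le C_K\|f\|_0,\qquad\sup_{\mathcal I}\|\psi\|_0+\|\delta\nabla\psi\|_{0,\mathcal I}\le C_K\big(\|\psi(t_0)\|_0+\|(f,g)\|_{0,\mathcal I}\big),$$
$$\|(\nabla v,\pi)\|_{0,\mathcal I}+|\zeta|_{(0)}\le C_K\big(|\zeta(t_0)|_{-1}+\|(f,g)\|_{0,\mathcal I}+\|f_\Gamma\|_{L^2H_\Gamma^{-1/2}}+\|h\|_{L^2H_\Gamma^{-3/2}}\big).$$

*Proof.* The first two are the basic energy estimates. For (S), first freeze $X$ at $X_0=X(t_0)$ and change variables by $X_0$. For given $\zeta$, the first two equations become the periodic Stokes problem with bounded positive viscosity. It has a unique solution, with
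$$\|(\nabla v,\pi)\|_0\le C_K\big(|\zeta|_{-1/2}+|f_\Gamma|_{-1/2}+\|(f,g)\|_0\big).$$
Let $v=\mathcal V\zeta$ be the solution for $f=f_\Gamma=g=0$. Korn's inequality gives
$$-\langle\zeta,N\cdot v\rangle_\Gamma\ge C_K^{-1}\|\nabla v\|_0^2 .$$

The surface $X_0(\Gamma)$ has $C^4$ charts and a tubular neighbourhood controlled by $K$. Let $\Delta_0$ be its Laplacian. For $\chi\in H^{5/2}(X_0(\Gamma))$, extend $n\times\nabla\chi$ to $H^2(\mathbb T^3)$ and let $\psi$ be the curl of the extension. Then $\psi$ is divergence free with mean zero, $n\cdot\psi=\Delta_0\chi$, and $\|\psi\|_{H^1}\le C_K|\chi|_{5/2}$. Testing with $\psi$ bounds $\langle\zeta,(1-\Delta_0)\chi\rangle$, and so
$$|\zeta|_{-1/2}\le C_K(\|\nabla v\|_0+|\zeta|_{-1}).$$

Give $H^{-1}_\Gamma$ the inner product $(\zeta,\zeta')_*=\int_\Gamma\zeta\,(1-\Delta_0)^{-1}\zeta'\,|N|\,dS$. The operator $\mathcal K(X_0)-(1-\Delta_0)(n\,\cdot)$ has order one. Therefore
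$$-(\mathcal K(X_0)\mathcal V\zeta,\zeta)_*\ge-\langle\zeta,N\cdot v\rangle_\Gamma-C_K|v|_{1/2}|\zeta|_{-3/2}\ge C_K^{-1}|\zeta|_{-1/2}^2-C_K|\zeta|_{-1}^2.$$
Lions' theorem [9, Chapter 3] states that a bounded operator $V\to V'$ satisfying such a Gårding inequality in a Hilbert triple $V\subset H\subset V'$ gives a well-posed evolution in $L^2V\cap CH$, for data in $H$ and sources in $L^2V'$. Apply it to $H_\Gamma^{-1/2}\subset H_\Gamma^{-1}\subset H_\Gamma^{-3/2}$. This proves the claim for frozen coefficients.

By (3.1), restoring the time dependence is a perturbation of norm at most $C_K\varsigma$ between the solution and data spaces. A Neumann series finishes the proof. ∎

Put $\mathcal M=1+\|F(t_0)\|_m+\tau^{1/2}\|\nabla u\|_{m,\mathcal I}$. Then $\sup_{\mathcal I}(\|F\|_m+|X|_{m+1/2})\le C\mathcal M$. The next estimates are linear in $\mathcal M$.

**Lemma 3.2.** *Suppose that the norms below are finite, and that $f_\Gamma=g=h=0$ in (S). Then, respectively,*
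$$\|\nabla\psi\|_{m,\mathcal I}\le C_K\big(\|f\|_{m,\mathcal I}+\mathcal M[\nabla\psi]\big),\tag{3.2}$$
$$\sup_{\mathcal I}\|\psi\|_m+\|\delta\nabla\psi\|_{m,\mathcal I}\le C_K\big(\|\psi(t_0)\|_m+\|(f,g)\|_{m,\mathcal I}+\mathcal M[\delta\nabla\psi]\big),\tag{3.3}$$
$$
\begin{aligned}
\|(\nabla v,\pi)\|_{m,\mathcal I}+|\zeta|_{(m)}\le{}&C_K\big(|\zeta(t_0)|_{m-1}+\|f\|_{m,\mathcal I}\big)\\
&+C_K\mathcal M\big([(\nabla v,\pi)]+\|v\|_{L^2H_\Gamma^{m-1/2}}+\|\zeta\|_{L^2H_\Gamma^{m-3/2}}\big).
\end{aligned}\tag{3.4}
$$

*Proof.* Let $a$ be a polynomial in $F$ with piecewise constant coefficients. Regard it as a function of $x$ with values in $\mathcal H=H^1(\mathcal I)$, normed by
$$|a|_{\mathcal H}^2=|a(t_0)|^2+\tau\int_{\mathcal I}|a_t|^2dt.$$
Then $\sup_{\mathcal I}|a|\le\sqrt2|a|_{\mathcal H}$. By (3.1) and the Moser estimates of Lemma B.1, $a$ is bounded by $C_K$ in $L^\infty(\mathbb T^3;\mathcal H)$ and by $C_K\mathcal M$ in $H^m_{co}(\mathbb T^3;\mathcal H)$.

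Let $|\beta|+|\beta'|\le m$ and $j=|\beta'|<m$. Apply (B.1) to $a$ with values in $\mathcal H$, and to a function $b$ with values in $L^2(\mathcal I)$. Hölder's and Young's inequalities give, for any $\vartheta>0$,
$$\|Z^\beta a\,Z^{\beta'}b\|_{0,\mathcal I}\le C_K(\mathcal M[b])^{1-j/m}\|b\|_{m,\mathcal I}^{j/m}\le\vartheta\|b\|_{m,\mathcal I}+C_{K,\vartheta}\mathcal M[b].\tag{3.5}$$

The fields $Z$ annihilate piecewise constant functions, and
$$Z\nabla\psi=\nabla Z\psi-(\nabla Z)^T\nabla\psi,\qquad Z\operatorname{div}V=\operatorname{div}(ZV-(V\cdot\nabla)Z).$$
Applying $Z^\alpha$ with $|\alpha|\le m$ therefore gives problems of the same form. Their bulk data are smooth combinations of conormal derivatives of the original data and of the products in (3.5), with $b=\nabla\psi$, $\delta\nabla\psi$ or $(\nabla v,\pi)$.

In (S) there are also surface data. The new $h$ is the commutator $Z^\alpha\mathcal K(X)v-\mathcal K(X)Z^\alpha v$. The new $f_\Gamma$ is a smooth combination of terms $Z^\beta N\,Z^{\beta'}\zeta$, with $\beta,\beta'$ as above. We have
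$$|b_2|_{m-1/2}+|b_1|_{m-3/2}+|N|_{m-1/2}\le C_K\mathcal M.$$
Since $m\ge10$, one factor in every product lies in $H^3_\Gamma$, which acts by multiplication on $H^r_\Gamma$ for $|r|\le3$. Thus
$$|h|_{-3/2}\le C_K\mathcal M|v|_{m-1/2},\qquad|f_\Gamma|_{-1/2}\le C_K\mathcal M|\zeta|_{m-3/2}.$$
Apply Lemma 3.1, sum over $\alpha$, and choose $\vartheta$ small. ∎

For two maps $X,X'$ satisfying (3.1), the same multiplier property gives
$$|\zeta(N-N')|_{-1/2}+|(\mathcal K(X)-\mathcal K(X'))v|_{-3/2}\le C_K\|F-F'\|_0\,(|\zeta|_3+|v|_5).\tag{3.6}$$

Normal derivatives are recovered from two pointwise facts. First, in $U$,
$$\operatorname{div}V=\partial_s(V\cdot\nu)+O(|V|+|ZV|).\tag{3.7}$$
Second, let $\mathsf b_1,\mathsf b_2$ be bounded vectors with $|\mathsf b_1\times\mathsf b_2|$ bounded below. Then every matrix $B$ and scalar $\pi$ satisfy
$$|B|+|\pi|\le C\big(|B\mathsf b_1|+|B\mathsf b_2|+|\operatorname{tr}B|+|(\mu(B+B^T)-\pi\mathbb I)(\mathsf b_1\times\mathsf b_2)|\big).\tag{3.8}$$
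To see this, use an orthonormal frame whose third vector is parallel to $\mathsf b_1\times\mathsf b_2$. The first two terms control the first two columns of $B$, the trace controls $B_{33}$, and the last term controls $B_{13}$, $B_{23}$ and $\pi$.

The tangential components of $\partial_s\nabla\psi$ are $O(|Z\nabla\psi|)$. If $V=\mathsf aG\nabla\psi+f$ with $\mathsf a>0$ piecewise constant, then (3.7) controls the normal component. Hence
$$\|\nabla\psi\|_{H^1_\pm}\le C_K\big(\|\operatorname{div}V\|_0+\|\nabla\psi\|_1+\|f\|_{H^1_\pm}+\|F\|_{H^1_\pm}\|\nabla\psi\|_{L^\infty}\big).\tag{3.9}$$
In (S) with $f_\Gamma=g=0$, the divergence of $\mathsf S_A(v,\pi)+f$ in each phase is a constant of size at most $C_K|\zeta|_0$. Use (3.7), and apply (3.8) to $(\partial_s\nabla v)A$ and $\partial_s\pi$ with $\mathsf b_a=F\mathsf t_a$. This gives
$$\|(\nabla v,\pi)\|_{H^1_\pm}\le C_K\big(|\zeta|_0+\|(\nabla v,\pi)\|_1+\|f\|_{H^1_\pm}+\|F\|_{H^1_\pm}\|(\nabla v,\pi)\|_{L^\infty}\big).\tag{3.10}$$

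These estimates yield the following result, proved in Appendix A.

**Proposition 3.1.** *Fix $\delta,\lambda>0$. Let $X(t_0)$ be volume preserving and bi-Lipschitz. Let $w(t_0)\in H^1(\mathbb T^3)$ correspond to nonnegative concentrations with zero total charge, and suppose that*
$$\|F(t_0)\|_Y+|\kappa(t_0)|_{m-1}+\|w(t_0)\|_Y\le K_0.$$
*Then (2.3)–(2.4), started from these data, has a unique regular solution on an interval whose length depends only on $K_0$ and the parameters. The limit problem (2.3), (2.6) also has a local regular solution.*

## 4. Convergence of Debye layers

### 4.1. The a priori assumption

For a regular solution of (2.3)–(2.4) on $[0,T']$, $T'\le T$, define
$$
\begin{aligned}
\mathcal Q(T')={}&\sup_{[0,T']}\big(\|(F,\nabla\varphi,w)\|_{L^\infty}+|X|_{m-1/2}\big)+\|(\nabla u,p)\|_{L^2L^\infty}\\
&+[(\delta\nabla w,\nabla\varphi_t)]+\|u\|_{L^2H_\Gamma^{m-1/2}}+\|\kappa\|_{L^2H_\Gamma^{m-3/2}},
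\end{aligned}
$$
with time norms taken over $(0,T')$. This quantity is continuous in $T'$, and $\mathcal Q(0)$ is bounded by (2.7).

**Proposition 4.1.** *There is a constant $C_*$ such that, for every $K\ge1$ and all $\delta\le\delta_0(K)$, the bound $\mathcal Q(T')\le K$ implies $\mathcal Q(T')\le C_*$.*

Throughout Section 4.2 we assume $\mathcal Q(T')\le K$ and take $\delta\le\delta_0(K)$ small. Constants $C$ and $O(\cdot)$ may depend on $L$, $T$, $m$, the fixed material data and the limit solution, but **not on $K$**. Constants $C_K$ may also depend on $K$. Neither kind depends on $\delta$, $\lambda$, $\theta$ or $T'$.

### 4.2. A priori estimates

#### 4.2.1. Conormal estimates

**Lemma 4.1.** *We have*
$$\sup_{[0,T']}\|(F,\nabla\varphi,w)\|_m+\|(\nabla u,p,\nabla\varphi_t,\delta\nabla w,J,P,I)\|_{m,(0,T')}+|\kappa|_{(m)}\le C_K.$$

*Proof.* Condition (3.1) holds on every subinterval $\mathcal I$ of length $\tau\le\tau(K)$. Put
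$$\mathcal S=1+\|(F,\nabla\varphi,w)\|_m+|\kappa|_{m-1},$$
$$\mathcal N=\sup_{\mathcal I}\mathcal S+\|(\nabla u,p,\nabla\varphi_t,\delta\nabla w)\|_{m,\mathcal I}+|\kappa|_{(m)},\qquad\mathcal B=\mathcal S(t_0)+\tau^{1/2}\mathcal N.$$
Integration in time gives $\mathcal M+\sup_{\mathcal I}\|(F,\nabla\varphi)\|_m\le C\mathcal B$.

The triple $(u,p,\kappa)$ solves (S) with $f=\epsilon(E\otimes E)A^T$. Each $w_i$ solves (P) with $f=D_iz_ic_iG\nabla\varphi$ and $g=\mathcal R_i$. By the Moser estimates, these data have norm at most $C_K\tau^{1/2}\mathcal N$ in $L^2H^m_{co}$. The factors multiplying $\mathcal M$ in Lemma 3.2 are controlled by $\mathcal Q$. Hence the left sides of (3.3) and (3.4) are at most $C_K\mathcal B$.

By (3.5), it follows that $\|(J,P)\|_{m,\mathcal I}\le C_K\mathcal B$. Also
$$\|G_t\nabla\varphi\|_m\le C_K\big(\|\nabla u\|_m+(1+\|(F,\nabla\varphi)\|_m)\|\nabla u\|_{L^\infty}\big).$$
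By (2.5), $\varphi_t$ solves (E) with $f=\epsilon G_t\nabla\varphi-\sum_i z_iJ_i$. So (3.2) and (3.5) give $\|(\nabla\varphi_t,I)\|_{m,\mathcal I}\le C_K\mathcal B$.

Thus $\mathcal N\le C_K\mathcal S(t_0)+C_K\tau^{1/2}\mathcal N$. Decrease $\tau(K)$ to absorb the last term, and iterate over successive intervals. ∎

#### 4.2.2. Error estimates

We first smooth out the jumps of $\bar w$ and $\bar J$. Choose smooth $\chi,\chi_0:\mathbb R\to[0,1]$ such that $\chi=0$ for $y\le-1$, $\chi=1$ for $y\ge1$, $\chi_0=0$ near $0$, and $\chi_0=1$ for $|y|\ge1$. Set
$$c_i^*=k_ie^{\lambda\theta_i\chi(y)}=k_i(1+\lambda w_i^*),\qquad J_i^*=\chi_0(y)\bar J_i,\qquad\tilde w=w-w^*,\qquad\tilde J=J-J^*.$$
For all other quantities, a tilde denotes the difference from the limit, as in $\tilde F=F-\bar F$. We have
$$|w^*-\bar w|+|\delta\nabla w^*|+|J^*-\bar J|+|\delta\operatorname{div}J^*|\le C\mathbf 1_\delta.\tag{4.1}$$
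Since each $Zs$ vanishes on $\Gamma$, both $w^*$ and $J^*$ are bounded in $H^m_{co}$ uniformly in $\delta$. By (2.4),
$$k_i\partial_t\tilde w_i+\delta\operatorname{div}\tilde J_i=\mathcal R_i+O(\mathbf 1_\delta).\tag{4.2}$$

**Lemma 4.2.** *For $0\le j\le m$,*
$$\sup_{[0,T']}\|(\tilde F,\nabla\tilde\varphi,\tilde w)\|_j+\|(\nabla\tilde u,\tilde p,\nabla\tilde\varphi_t,\delta\nabla w,\tilde J,\tilde P,\tilde I)\|_{j,(0,T')}+|\tilde\kappa|_{(j)}\le C_K\delta^{\frac{m-j}{2m}}.\tag{4.3}$$

*Proof.* By Lemma 4.1 and interpolation, it suffices to treat $j=0$. On a short interval $\mathcal I$, put
$$\mathcal S=\delta^{1/2}+\|(\tilde F,\nabla\tilde\varphi,\tilde w)\|_0+|\tilde\kappa|_{-1},$$
$$\mathcal N=\sup_{\mathcal I}\mathcal S+\|(\nabla\tilde u,\tilde p,\nabla\tilde\varphi_t,\delta\nabla\tilde w)\|_{0,\mathcal I}+|\tilde\kappa|_{(0)},\qquad\mathcal B=\mathcal S(t_0)+\tau^{1/2}\mathcal N.$$
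Then $\sup_{\mathcal I}\|(\tilde F,\nabla\tilde\varphi)\|_0\le C\mathcal B$. Consequently the function
$$W=(|\tilde F|+|\nabla\tilde\varphi|)\big(1+|\nabla\bar u|+|\bar p|+|\nabla\bar\varphi_t|\big)+|\tilde w|+\mathbf 1_\delta$$
satisfies $\|W\|_{0,\mathcal I}\le C\mathcal B$. We apply Lemma 3.1 three times, always with the coefficients of $X$.

First, $(\tilde u,\tilde p,\tilde\kappa)$ solves (S) with
$$|f|+|g|\le C_KW,\qquad f_\Gamma=\gamma\bar\kappa\tilde N,\qquad h=(\mathcal K(X)-\mathcal K(\bar X))\bar u.$$
Using (3.6), we obtain $\|(\nabla\tilde u,\tilde p)\|_{0,\mathcal I}+|\tilde\kappa|_{(0)}\le C_K\mathcal B$.

Second, $|\tilde J_i+D_ik_iG\delta\nabla\tilde w_i|+|\mathcal R|\le C_KW$. So (4.2) has the form (P), and
$$\sup_{\mathcal I}\|\tilde w\|_0+\|(\delta\nabla\tilde w,\tilde J)\|_{0,\mathcal I}\le C_K\mathcal B.$$

Third, $\operatorname{div}\tilde I=0$ and $|\tilde I+\epsilon G\nabla\tilde\varphi_t|\le C_K(W+|\nabla\tilde u|+|\tilde J|)$. The estimate for (E) gives $\|(\nabla\tilde\varphi_t,\tilde I)\|_{0,\mathcal I}\le C_K\mathcal B$.

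Thus $\mathcal N\le C_K\mathcal B$. We absorb and iterate as before, starting from $\mathcal S(0)\le C\delta^{1/2}$. The remaining terms are covered by (4.1) and by $|\tilde P|\le C_K(W+|\nabla\tilde u|+|\tilde p|)$. ∎

We can now remove the dependence on $K$ from tangential derivatives and normal fluxes. Define
$$\mathfrak g(t)=1+\|(Zu,Z\varphi_t,\delta Zw)\|_{L^\infty}+\|(P\nu,I\cdot\nu)\|_{L^\infty(U)}+\|(\nabla u,p,\nabla\varphi_t,\delta\nabla w)\|_{L^\infty(\mathbb T^3\setminus U')}.$$

**Corollary 4.1.** *We have $\|\mathfrak g\|_{L^2(0,T')}\le C$ and*
$$\|(Z\tilde X,Z\tilde\varphi)\|_{L^\infty L^\infty}+\|\tilde I\cdot\nu\|_{L^2L^\infty(U)}\le C_K\delta^{\frac12-\frac1m}.\tag{4.4}$$
*In $U$ we have $|F\mathsf t_a|+|Z\varphi|+|N|^{-1}\le C$ and $|N_t|\le C\mathfrak g$. Outside $U'$ we have $|F|+|\nabla\varphi|+|w|\le C$.*

*Proof.* The fields $\tilde P$ and $\tilde I$ are divergence free in each phase. Thus (B.5) and (4.3) give (4.4). They give the same $L^2L^\infty$ bound for $Z\tilde u$, $Z\tilde\varphi_t$, $\delta Zw$ and $\tilde P\nu$. Outside $U'$, the norm $\|\cdot\|_2$ controls the supremum. So every quantity in the statement is controlled by the limit solution, up to an error that tends to zero with $\delta$. For $N$, use $N=F\mathsf t_1\times F\mathsf t_2$. ∎

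#### 4.2.3. An entropy estimate on normal lines

**Lemma 4.3.** *On almost every normal line, for $|\delta y_0|\le s_0$ and $t\le T'$,*
$$\int_{y_0-1}^{y_0+1}|w|\,dy\le C.\tag{4.5}$$
*Moreover, on $\mathbb T^3$,*
$$|F|+|\nabla\varphi|\le C,\qquad|\nabla u|+|p|\le C\mathfrak g,\qquad|\nabla\varphi_t|\le C(\mathfrak g+|\delta\nabla w|).\tag{4.6}$$

*Proof.* **Step 1. Equations on a line.** Put
$$a=|N|^2=\nu\cdot G\nu,\qquad e=N\cdot E,\qquad j_i=J_i\cdot\nu,\qquad \tilde j_i=\tilde J_i\cdot\nu.$$
By Corollary 4.1, $C^{-1}\le a\le C$ and $|a_t|\le C\mathfrak g$. We work on the window $|y-y_0|\le\delta^{-1/2}$, which lies in $U$. The letter $r$ denotes any function with $\iint r^2\,dy\,dt\le C_K\delta^{1/4}$ there.

By (4.4) and $m\ge10$, the function $\tilde I\cdot\nu$ is such a remainder. By (B.4), so is $\delta f$ whenever $\|f\|_{2,(0,T')}\le C_K$. Hence (3.7), (4.2) and the definitions of $I$ and $J$ give
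$$
\begin{aligned}
k_i\partial_tw_i+\partial_y\tilde j_i&=\mathcal R_i+O(\mathbf 1_\delta)+r,\\
\epsilon\,\partial_t\tilde e+\textstyle\sum_iz_i\tilde j_i&=O(\mathbf 1_\delta)+r,\\
j_i&=-D_i(k_ia\,\partial_yw_i-z_ic_ie)+r.
\end{aligned}\tag{4.7}
$$
On almost every line, $w_i$ and $\tilde j_i$ belong to $L^2_tH^1_y$ across $y=0$. So no interface terms arise below.

**Step 2. The entropy.** We make the entropy quadratic at small concentrations, so that no lower bound on $c$ is needed. Let $\Lambda(x)=\log x$ for $x\ge1$ and $\Lambda(x)=x-1$ for $x\le1$, and let $\Phi(x)=\int_1^x\Lambda$. Define
$$\eta=\lambda^{-2}\sum_ic_i^*\Phi(c_i/c_i^*),\qquad\ell_i=\lambda^{-1}\Lambda(c_i/c_i^*),\qquad\hat c_i=\max(c_i,c_i^*)\ge C^{-1}.$$
Each $\ell_i$ is continuous at $y=0$, and
$$\eta_t=\sum_i\ell_ik_i\partial_tw_i,\qquad\hat c_i\,\partial_y\ell_i=k_i\partial_yw_i-\theta_i\chi'c_i.$$
The inequalities $(x-1)^2/\max(x,1)\le2\Phi(x)\le(x-1)^2$ and $\Lambda^2\le2\Phi$ give
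$$\sum_i\frac{\tilde w_i^2}{\hat c_i}+|\ell|^2\le C\eta\le C|\tilde w|^2,\qquad|w|+|c|\le C(1+\eta).\tag{4.8}$$

We claim that
$$\mathcal R\cdot\ell\le C(\eta+\mathbf 1_\delta).\tag{4.9}$$
If $|c-c^*|\le1$, this follows from $|\mathcal R|\le C(|\tilde w|+\mathbf 1_\delta)$ and (4.8). Otherwise write
$$\lambda^2\mathcal R\cdot\ell=R(c)\cdot\log(\hat c/c^*)-\sum_iR_i(c)(1-c_i/c_i^*)_+ .$$
The vector $\log(c^*/\bar c)$ is parallel to $\theta$, so $R(\hat c)\cdot\log(\hat c/c^*)\le0$. By (2.2) we also have $|R(c)-R(\hat c)|\le C(1+|c|)$ and $-R_i(c)\le C(1+|c|)c_i$. Hence
$$\lambda^2\mathcal R\cdot\ell\le C(1+|c|)\log(2+|c|)\le C\lambda^2\eta,$$
which proves (4.9).

Put $\xi_i=a\,\partial_y\ell_i-z_i\tilde e$. The last line of (4.7) becomes $\tilde j_i=-D_i\hat c_i\xi_i+\beta_i+r$, where
$$\beta_i=-D_i\big(z_i(\hat c_i-c_i)\tilde e+a\theta_i\chi'c_i-z_i(c_i-\bar c_i)\bar e\big)+O(\mathbf 1_\delta).$$
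By (4.8), $\beta_i^2/\hat c_i\le C(\eta+\tilde e^2+\mathbf 1_\delta)$. Young's inequality then gives
$$\tilde j_i\xi_i\le C(\eta+\tilde e^2+\mathbf 1_\delta+r^2).\tag{4.10}$$

**Step 3. Integration.** Choose a cutoff $0\le\omega(y)\le1$ supported in the window, equal to $1$ on its middle half, with $|\omega'|\le C\delta^{1/2}$. Let
$$H(t)=\int\omega\Big(\eta+\frac{\epsilon\tilde e^2}{2a}\Big)dy.$$
By (2.7), (4.8) and (B.4), $H(0)\le C$. From (4.7),
$$
\begin{aligned}
H'\le{}&\int\omega\Big(\frac1a\sum_i\tilde j_i\xi_i+\mathcal R\cdot\ell+C|a_t|\tilde e^2+C(\mathbf 1_\delta+|r|)(|\ell|+|\tilde e|)\Big)dy\\
&+\int|\omega'||\tilde j||\ell|\,dy.
\end{aligned}
$$
Using (4.8)–(4.10), we obtain
$$H'\le C\mathfrak gH+C+C\int r^2dy+C\delta^{1/2}\int|\tilde j||\tilde w|\,dy.$$
By (4.3) and (B.4), the $L^2(dt\,dy)$ norms of $\tilde j$ and $\tilde w$ are at most $C_K\delta^{-1/m}$. The time integral of the last two terms is therefore at most $C_K(\delta^{1/4}+\delta^{1/2-2/m})\le1$. Gronwall's inequality gives $H\le C$, and (4.5) follows from (4.8).

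**Step 4. Pointwise bounds.** By (2.4) and (3.7),
$$\partial_y(\epsilon e)=\sum_iz_ik_i(w_i-\bar w_i)+O\big(\delta(|\mathbf D|+|Z\mathbf D|)\big).\tag{4.11}$$
At each time the last term has $L^2(dy)$ norm at most $C_K\delta^{1/2}$. Thus $\epsilon e$ is bounded in $W^{1,1}(y_0-1,y_0+1)$, and $|e|\le C$ in $U'$. The components $E\cdot F\mathsf t_a=-\mathsf t_a\cdot\nabla\varphi$ are bounded by Corollary 4.1. Hence $|E|\le C$.

Now apply (3.8) to $B=\nabla uA$ and $p$, with $\mathsf b_a=F\mathsf t_a$. We have $B\mathsf b_a=\nabla u\,\mathsf t_a$, $\operatorname{tr}B=0$ and
$$(\mu(B+B^T)-p\mathbb I)N=P\nu-\epsilon eE.$$
It follows that $|B|+|p|\le C\mathfrak g$. Since $F_t=BF$, Gronwall's inequality at each point gives $|F|\le C$. Because $\det F=1$, the quantities $A$, $G$, $G^{-1}$ and $\nabla\varphi=-F^TE$ are bounded by $C$, and $|\nabla u|+|G_t|\le C\mathfrak g$.

Finally, $\epsilon G\nabla\varphi_t=-I-\epsilon G_t\nabla\varphi+\sum_i z_iJ_i$. The normal component of this identity, together with $|Z\varphi_t|\le\mathfrak g$, gives the last bound in (4.6). Outside $U'$, all of (4.6) is contained in Corollary 4.1. ∎

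#### 4.2.4. Estimates on the Debye scale

**Lemma 4.4.** *We have $|w|\le C$, $\sup_{[0,T']}\|\delta\nabla w\|_0\le C$ and $[\delta\nabla w]\le C$.*

*Proof.* Extend all functions periodically to $\mathbb R^3$ and use $x/\delta$ as the space variable. In this proof, $\nabla$ and all space integrals refer to that variable, while $\mathsf b$ denotes the unscaled gradient of $\varphi$. Then
$$k_i\partial_tw_i=\operatorname{div}(\mathsf a_i\nabla w_i+f_i)+\mathcal R_i,\qquad\mathsf a_i=D_ik_iG,\qquad f_i=D_iz_ic_iG\mathsf b.\tag{4.12}$$
By (4.6) and (2.2),
$$C^{-1}\le\mathsf a_i\le C,\qquad |f_i|\le C(1+|w_i|),\qquad|\mathcal R|\le C(1+|w|)^2.$$
Let $\omega=e^{-|x-x_0|}$, with $x_0\in\mathbb R^3$ arbitrary.

**Step 1. The bound on $w$.** On a unit interval, $\sup v^2\le C\int(v^2+|v||v'|)$. Apply this along normal lines with (4.5), and use $|w|\le C$ outside $U'$. We obtain
$$\int(1+|w|)v^2\le C\|v\|_{L^2}\|v\|_{H^1},\qquad v\in H^1(\mathbb R^3).\tag{4.13}$$

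We now use the Moser–Alikakos iteration [1]. For $\mathsf p=2,4,8,\dots$, test (4.12) with $\mathsf p\,\omega|w_i|^{\mathsf p-2}w_i$ and put $v_i=\omega^{1/2}|w_i|^{\mathsf p/2}$. Summing over $i$ and using Young's inequality gives
$$\frac d{dt}\sum_i\int k_iv_i^2+C^{-1}\|\nabla v\|_{L^2}^2\le C\mathsf p^2(1+\|v\|_{L^2}^2)+C\mathsf p\int(1+|w|)(\omega+|v|^2).$$
Use (4.13), and then Nash's inequality $\|v\|_{L^2}^2\le\vartheta\|\nabla v\|_{L^2}^2+C\vartheta^{-3/2}\|v\|_{L^1}^2$ with $\vartheta$ a small multiple of $\mathsf p^{-2}$. This yields
$$\frac d{dt}\sum_i\int k_iv_i^2\le C\mathsf p^5(1+\|v\|_{L^1}^2).$$
Let $M_{\mathsf p}=1+\sup_{t,x_0}\sum_i\int\omega|w_i|^{\mathsf p}$. Covering $\mathbb R^3$ by unit balls gives $\|v\|_{L^1}\le CM_{\mathsf p/2}$. Therefore
$$M_{\mathsf p}\le CL^{\mathsf p}+C\mathsf p^5M_{\mathsf p/2}^2.$$
By (4.13), $M_1\le C$. Since $\prod_n(C2^{5n})^{2^{-n}}$ converges, $M_{\mathsf p}^{1/\mathsf p}$ stays bounded. Hence $|w|\le C$.

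**Step 2. The time derivative.** By (4.6) and Step 1,
$$|f_i|+|\mathcal R_i|\le C,\qquad|\partial_t\mathsf a_i|\le C\mathfrak g,\qquad|\partial_tf_i|\le C(|w_t|+\mathfrak g+|\nabla w|).$$
Test (4.12) with $\omega\,\partial_tw_i$, which is justified by time difference quotients. This gives
$$\frac d{dt}\sum_i\int\omega\big(\tfrac12\mathsf a_i\nabla w_i+f_i\big)\cdot\nabla w_i+C^{-1}\int\omega|w_t|^2\le C\mathfrak g\int\omega(1+|\nabla w|^2).$$
By (2.7) and Gronwall's inequality,
$$\sup_t\int\omega|\nabla w|^2+\int_0^{T'}\!\!\int\omega|w_t|^2\le C.\tag{4.14}$$
Averaging over $x_0$ proves the second assertion of the lemma.

**Step 3. The gradient.** Consider a unit cylinder in rescaled normal coordinates, centred at a point of $U'$. The proof of (B.3) gives, on this cylinder,
$$\|j_i\|_{L^\infty}\le C\Big(\|\partial_yj_i\|_{L^2}+\sum_{l=0}^3\|\nabla_{\tan}^lj_i\|_{L^2}\Big).$$
We have $\partial_yj_i=-k_i\partial_tw_i+\mathcal R_i+r$. So (4.14) bounds $j_i$ and $\partial_yj_i$ by $C$ in space-time $L^2$ on the cylinder. Each rescaled tangential derivative carries a factor $\delta$. By (B.4), the terms with $1\le l\le3$ therefore have $L^2$ norm in time at most $C\delta^{1/2}\|J\|_{5,(0,T')}\le1$.

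Thus $\|j_i(\cdot,x)\|_{L^2(0,T')}\le C$ at every point of $U'$. In the original variables, the definition of $J_i$ gives $|\delta\nabla w_i|\le C(1+|j_i|+|\delta Zw_i|)$. With Corollary 4.1, this proves $[\delta\nabla w]\le C$. ∎

### 4.3. Proof of Proposition 4.1

Lemmas 4.3 and 4.4 bound all bulk terms in $\mathcal Q(T')$ by $C$. By (4.3) with $j=m-1$ and the trace inequality (B.2), each surface term differs from its value for the limit solution by at most $C_K\delta^{1/(2m)}\le1$. Hence $\mathcal Q(T')\le C_*$, with $C_*$ independent of $K$. ∎

### 4.4. Proof of Theorem 2.1

Enlarge $C_*$ so that $\mathcal Q(0)\le C_*$, and fix $K=C_*+1$ and $\delta\le\delta_0(K)$. Proposition 3.1 gives a unique maximal regular solution on some interval $[0,T^*)$. By continuity and Proposition 4.1, $\mathcal Q(T')\le C_*$ whenever $T'\le T$ and $T'<T^*$.

Suppose that $T^*\le T$. Lemmas 4.1 and 4.4 bound $\|F\|_m$, $|\kappa|_{m-1}$ and $\|w\|_Y$ on $[0,T^*)$, where constants may now depend on $\delta$. By (2.4) and (3.9), $\|\nabla\varphi\|_{H^1_\pm}\le C_\delta(1+\|F\|_{H^1_\pm})$. Then (3.10) gives
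$$\|F_t\|_{H^1_\pm}\le C_\delta\big(1+\|(\nabla u,p)\|_1+\|(\nabla u,p)\|_{L^\infty}\big)\big(1+\|F\|_{H^1_\pm}\big).$$
By Gronwall's inequality, $\|F\|_Y$ stays bounded. Proposition 3.1 then extends the solution beyond $T^*$, a contradiction.

So the solution exists on $[0,T]$. Estimate (2.8) follows from Lemma 4.2 and $\|w^*-\bar w\|_m\le C\delta^{1/2}$. ∎

### 4.5. Proof of Theorem 2.2

Take $\Psi=X\circ\bar X^{-1}$. Composition with the volume-preserving bi-Lipschitz map $\bar X^{-1}$ is bounded on $H^1$, $L^2$ and $H^{-1}$. In Lagrangian variables, the difference of the two charge distributions is $\operatorname{div}\tilde{\mathbf D}$. The $\delta^{1/2}$ bounds therefore follow from (2.8) with $j=0$. By (B.3),
$$\|\tilde X\|_{L^\infty}^2\le C\|\tilde F\|_0\|\tilde F\|_2\le C\delta^{1-1/m}.$$

For the lower bound, fix $t$ with $q(t)\not\equiv0$. The function $\epsilon\bar e$ is continuous up to $\Gamma$ from each side, and its jump is $q|\bar N|$. On the other hand, by (4.11) and Lemma 4.4, $\epsilon e$ is bounded in $H^1(-1,1)$ as a function of $y$, uniformly in the line and in $\delta$.

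Hence there are $c_0>0$ and a nonempty open subset of $\Gamma$, both independent of $\delta$, with the following property. For small $\delta$, on almost every line through this subset, $|\tilde e|\ge c_0$ on at least one of the intervals $-c_0<y<0$ and $0<y<c_0$. Now $\tilde e=N\cdot\tilde E+\tilde N\cdot\bar E$, and $\tilde N\to0$ uniformly by (4.4). So $|\tilde E|$ is bounded below on a set of volume comparable to $\delta$. ∎

## Appendix A. Proof of Proposition 3.1

Here $\delta$ and $\lambda$ are fixed.

**Step 1. Linear solvability in $Y$.** Assume (3.1) and $\|F(t_0)\|_Y+\tau^{1/2}\|\nabla u\|_{L^2Y}\le K_0+1$. We claim that the solutions of (E), (P) and (S), the last with $f_\Gamma=g=h=0$, satisfy respectively
$$
\begin{gathered}
\|\nabla\psi\|_Y\le C_1\|f\|_Y,\\
\begin{aligned}
\|\psi\|_{L^\infty Y}+\|\nabla\psi\|_{L^2Y}+\|\psi_t\|_{0,\mathcal I}\le C_1\big(&\|\psi(t_0)\|_Y+\|(f,g)\|_{L^2Y}\\
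&+\|f(t_0)\|_0+\|f_t\|_{L^1L^2}\big),
\end{aligned}\\
\|(\nabla v,\pi)\|_{L^2Y}+|\zeta|_{(m)}\le C_1\big(|\zeta(t_0)|_{m-1}+\|f\|_{L^2Y}\big).
\end{gathered}\tag{A.1}
$$
Here $\psi(t_0)\in H^1(\mathbb T^3)$ in (P), and $C_1$ depends only on $K_0$ and the parameters.

For (P), testing a Galerkin approximation with its time derivative bounds $\psi_t$ in $L^2L^2$ and $\psi$ in $L^\infty H^1$. If the remaining norms are finite, add (3.9) or (3.10) to the corresponding estimate of Lemma 3.2. For (E), do this with the coefficients held fixed at a given time. The supremum norms and lower-order norms on the right are absorbed using Lemma 3.1, interpolation on $\Gamma$, and the following consequence of Lemma B.1:
$$\|b\|_{L^\infty}+\|b\|_{m-1}\le\vartheta\|b\|_Y+C_\vartheta\|b\|_0.$$

To remove the finiteness assumption, approximate $F$ in $H^1Y$ by piecewise smooth matrices. Independently, approximate $X|_\Gamma$ in $CH_\Gamma^{m+1/2}$ by smooth maps. Lemma 3.1 persists under these small perturbations. The other estimates use neither the gradient structure of $F$ nor its relation to $X|_\Gamma$, apart from the bounds on their norms.

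For the approximate coefficients, difference quotients along the flows of $Z$ give conormal regularity. Then (3.7) and (3.8) give $H^1_\pm$ regularity. So (A.1) holds uniformly and passes to the weak limit. Continuity in time follows from the embedding $L^2V\cap H^1V'\subset CH$ applied to conormal derivatives, and from $L^2H^2\cap H^1L^2\subset CH^1$ in each phase [9].

**Step 2. The iteration.** Consider pairs $(X,w)$ with the given initial values, with $u=X_t$ of mean zero, and with
$$\|\nabla u\|_{L^2Y}+\|w\|_{L^\infty Y}+\|w_t\|_{0,\mathcal I}\le\rho.$$
This set is nonempty. By weak lower semicontinuity, it is complete for the metric
$$\mathrm d=\|\nabla(u_1-u_2)\|_{0,\mathcal I}+\|w_1-w_2\|_{L^\infty L^2}.$$
Step 1 applies once $\tau^{1/2}\rho$ is small.

Define $\varphi$ by the Poisson equation in (2.4), with the mean of the right side removed. The operator $\nabla\Delta^{-1}$ is bounded on $Y$, since it and its iterated commutators with $Z$ have order $-1$. So this equation has the form (E). Using (A.1) and differentiating in time, we obtain
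$$\|\nabla\varphi\|_{L^\infty Y}+\|\nabla\varphi_t\|_{0,\mathcal I}\le C(\rho).$$

Let $(u',p',\zeta)$ solve (S) with $f=\epsilon(E\otimes E)A^T$ and $\zeta(t_0)=\kappa(t_0)$, and put $X'=X(t_0)+\int_{t_0}^tu'$. Let $w_i'$ solve (P) with $f=D_iz_ic_iG\nabla\varphi$, $g=\mathcal R_i(w)$ and the given initial value. The right sides of the last two estimates in (A.1) are at most $C_2+C(\rho)\tau^{1/2}$, with $C_2$ independent of $\rho$. Hence $(X,w)\mapsto(X',w')$ preserves the set if $\rho$ is chosen large and then $\tau$ small.

**Step 3. Contraction.** For two inputs,
$$\|F_1-F_2\|_{L^\infty L^2}\le\tau^{1/2}\mathrm d,\qquad\|\nabla(\varphi_1-\varphi_2)\|_{L^\infty L^2}\le C(\rho)\,\mathrm d.$$
The differences of the outputs solve (S) and (P) with the coefficients of $X_1$. Their bulk data are bounded pointwise by
$$C(\rho)\big(|F_1-F_2|(1+|\nabla u_2'|+|p_2'|+|\nabla w_2'|)+|\nabla(\varphi_1-\varphi_2)|+|w_1-w_2|\big),$$
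and their surface data are bounded by (3.6). Lemma 3.1 gives $\mathrm d'\le C(\rho)\tau^{1/2}\mathrm d$. So there is a unique fixed point for small $\tau$. Any two regular solutions with the same data are fixed points in a common set on a short interval, which gives uniqueness.

**Step 4. Identification.** At the fixed point, $\zeta_t=\partial_t\kappa(X)$, so $\zeta=\kappa(X)$. Since $\int_\Gamma\kappa N\,dS=0$, constant test functions are also admissible in (S). Piola's identity gives $\int\operatorname{tr}(\nabla uA)\,dx=0$. Hence $\operatorname{tr}(\nabla uA)=0$ and $\det F=1$.

The total charge is conserved, so (2.4) holds. Then (2.5) and (A.1) give $\nabla\varphi_t\in L^2Y$. Finally, test the equation for $c_i$ with $\min(c_i/k_i,0)$. Where $c_i<0$, (2.2) and the boundedness of $c$ give $R_i(c)\ge-C|\min(c,0)|$. Gronwall's inequality yields $c\ge0$.

For the limit problem, iterate on pairs $(X,\varphi)$ with $\|\nabla u\|_{L^2Y}+\|\nabla\varphi\|_{L^\infty Y}\le\rho$, and replace $w$ by $\nabla\varphi$ in the metric. Define $X'$ as before, and define $\varphi'$ by
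$$\operatorname{div}\Big(\epsilon G\nabla\varphi'-\epsilon\nabla\bar\varphi(0)+\int_0^t\sigma G\nabla\varphi\,dt'\Big)=0,$$
with $\varphi'+E_*\cdot x$ periodic. The estimates for (E) give $\|\nabla\varphi'\|_{L^\infty Y}\le C_2+C(\rho)\tau$ and a Lipschitz factor $C(\rho)\tau^{1/2}$. The argument concludes as above. ∎

## Appendix B. Some analytic tools

Let $\varrho$ be a smooth function that equals $s$ in $U$ and vanishes only on $\Gamma$. For $Z$ we take the fields
$$\operatorname{curl}(\varrho\,b\,e_j),\qquad b\in\{1,\sin x_l,\cos x_l\},\quad1\le j,l\le3.$$
They are divergence free and tangent to $\Gamma$. Their smooth combinations include $\nabla\varrho\times e_j$ and $\varrho\,e_l\times e_j$, and hence all smooth fields tangent to $\Gamma$. The next lemma collects standard facts about conormal spaces (cf. [7, 10]).

**Lemma B.1.** *For $|\alpha|=j\le m$, and for $f$ with values in any separable Hilbert space,*
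$$\|Z^\alpha f\|_{L^{2m/j}}\le C\|f\|_{L^\infty}^{1-j/m}\|f\|_m^{j/m},\qquad\|f\|_j\le C\|f\|_0^{1-j/m}\|f\|_m^{j/m},\tag{B.1}$$
*with $C$ independent of that space. For scalar $f$,*
$$|f|_{j+1/2}\le C(\|f\|_0+\|\nabla f\|_j),\tag{B.2}$$
$$\|f\|_{L^\infty}^2\le C\|f\|_{H^1_\pm}\|f\|_3,\tag{B.3}$$
$$\operatorname*{ess\,sup}_{x'\in\Gamma}\|f(x',\cdot)\|_{L^2(dy)}\le C\delta^{-1/2}\|f\|_2.\tag{B.4}$$
*If $\operatorname{div}V=0$ in each phase, then*
$$\|Z\psi\|_{L^\infty}^2\le C\|\nabla\psi\|_1\|\nabla\psi\|_3,\qquad\|V\cdot\nu\|_{L^\infty(U)}^2\le C\|V\|_1\|V\|_3.\tag{B.5}$$
*For smooth $\Xi$, the Moser estimates*
$$\|fg\|_m\le C(\|f\|_{L^\infty}\|g\|_m+\|g\|_{L^\infty}\|f\|_m),\qquad\|\Xi(f)\|_m\le C(\|f\|_{L^\infty})(1+\|f\|_m)$$
*hold. The space $Y$ is an algebra of functions that are continuous up to $\Gamma$ from each side, and piecewise smooth functions are dense in it.*

*Proof.* Since $\operatorname{div}Z=0$, integration by parts gives $\|Zf\|_{L^a}^2\le C\|f\|_{L^b}\|Z^2f\|_{L^c}$ whenever $a\ge2$ and $2/a=1/b+1/c$. This holds for Hilbert-valued $f$. Iterating it gives (B.1), and the Moser estimates follow by Hölder's inequality. Friedrichs mollification justifies these computations. Even reflection in $s$ followed by mollification gives the density statement.

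Inequality (B.2) is the trace theorem applied to $Z^\alpha f$. Inequality (B.4) follows from $H^2(\Gamma)\subset L^\infty(\Gamma)$. For (B.3), on each side of $\Gamma$ we have
$$\Big|\frac d{ds}|f(\cdot,s)|_{3/2}^2\Big|\le C|\partial_sf(\cdot,s)|_0\,|f(\cdot,s)|_3.$$
Integrate in $s$ and use $H^{3/2}(\Gamma)\subset C(\Gamma)$. Away from $\Gamma$, use Agmon's inequality. Finally, (B.5) follows from (B.3) and (3.7). ∎

**Lemma B.2.** *For every smooth $q_0$ of mean zero, and for bounded $\lambda$ and $\theta$, there are nonnegative initial concentrations of zero total charge that satisfy (2.7) with $L$ independent of $\delta$.*

*Proof.* Take $w_{0,i}=w_i^*+\alpha_i(x')\,b(y)$, where $b\ge0$ is a nonzero smooth function supported in $(-1,1)$. Let $\mathsf j$ be the Jacobian of the normal coordinates. Valences of both signs occur, so we can choose $\alpha_i\ge0$, uniformly bounded in every $C^k(\Gamma)$, such that
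$$\delta^{-1}\int\sum_iz_ik_i(w_{0,i}-\bar w_i)\,\mathsf j\,ds=q_0(x').$$
Integration along normal lines gives $\operatorname{div}(\epsilon\tilde E(0)-f)=0$, where $f$ is parallel to $\nu$, is supported in $\{|s|\le\delta\}$, and has bounded conormal derivatives. Since $\epsilon$ is piecewise constant, induction on the number of conormal derivatives gives $\|\tilde E(0)\|_m\le C\|f\|_m\le C\delta^{1/2}$. Applying (B.5) to $\tilde\varphi(0)$ and to $\epsilon\tilde E(0)-f$ bounds $E(0)$ uniformly. The bounds on $w_0$ follow from its definition. ∎
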